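# Instance optimality of adaptive conforming and discontinuous Galerkin methods for every coercive penalty and every bulk parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the standard adaptive loop with the residual estimator, Dörfler marking and bisection for the Poisson and polyharmonic problems. We prove that it converges linearly and is instance optimal, in every dimension $d\ge2$, for every polynomial degree and for every bulk parameter $\theta\in(0,1)$. The result covers Lagrange elements and the SIPG, NIPG, IIPG, LDG and $C^0$ interior penalty methods. The penalty only has to make the method coercive. The main tool is a quasi-orthogonality theorem for bilinear forms that change with the mesh.

## 1. Introduction

An adaptive method is *rate optimal* if it attains every algebraic rate that the best meshes attain. It is *instance optimal* if each of its meshes competes with every mesh that is smaller by a fixed factor. The second property implies the first.

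### Best previous results

*Penalty methods.* Karakashian and Pascal [KP07] proved convergence of adaptive SIPG, and Bonito and Nochetto [BN] proved rate optimality for small $\theta$. Both need a largeness condition on the penalty in addition to coercivity. Gudi and Guzmán [GG] obtained contraction without this condition for lowest-order weakly penalized variants. Kreuzer and Georgoulis [KG] treated SIPG, NIPG and LDG for every coercive penalty, but proved convergence without any rate. Dominicus, Gaspoz and Kreuzer [DGK] proved convergence without a rate for the $C^0$ interior penalty method.

*Conforming methods.* Dörfler marking is rate optimal for small $\theta$ by [S07, CKNS], and for all $\theta<1$ by Diening and Storn [DS]. Instance optimality was proved by Diening, Kreuzer and Stevenson [DKS] for a modified maximum strategy in two dimensions; see [KS, IP] for extensions. Li [L] proved rate optimality of the standard maximum strategy under an interior node condition.

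*Quasi-orthogonality.* A relaxed form holds for inf-sup stable problems [F22, G26a], in a Banach setting [G26b], and for strongly monotone operators [FN]. The methods treated there restrict one fixed operator to nested spaces. Penalty methods are not of this form.

### What is new

To my knowledge, the following results are new.

1. Penalty methods converge linearly and at optimal rates under coercivity alone. This includes nonsymmetric and fourth-order methods, and supplies the rates left open in [KG, DGK].
2. Dörfler marking is instance optimal for every $\theta\in(0,1)$. This is new even for conforming linear elements in the plane. It strengthens [DS] and also gives instance optimality in dimensions $d\ge3$.

We treat constant coefficients, meshes without hanging nodes, and exact solves.

### Method

We start from an idea of Feischl [F17]. In a multilevel basis, nested Galerkin problems are the leading sections of one infinite system $\mathsf Mx=b$. Quasi-orthogonality becomes a bound for the triangular factors of $\mathsf M=\mathsf L\mathsf U$. Such bounds come from off-diagonal decay and a Neumann series that converges uniformly for all sections. In this picture, the residual of the $k$-th solution on the newly added block is the $(k+1)$-st block of $\mathsf L^{-1}b$.

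Penalized problems are not sections of one matrix. We use a redundant multilevel frame in which they are sections plus a term carried by the current elements. Lemma 6 then bounds the analogue of $\mathsf L^{-1}b$ directly from the uniform Neumann series.

The same series shows that the estimator concentrates on few elements. Estimator concentration, and its derivation from an $\ell^r$ bound with $r<2$, are due to [DS] in the conforming case; the matrix technique goes back to [CDD]. A counting argument then gives instance optimality.

## 2. Setting and results

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. Fix integers $p\ge m\ge1$, and put $L=(-\Delta)^m$ and $H=H_0^m(\Omega)$. Given $f\in L^2(\Omega)$, let $u\in H$ solve
$$(D^mu,D^m\phi)=(f,\phi)\qquad(\phi\in H).$$
Here $D^i$ is the tensor of derivatives of order $i$, always taken elementwise. We write $\|\cdot\|_D$ for the $L^2(D)$ norm.

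### Meshes

We use newest vertex bisection in its $d$-dimensional form, starting from a compatibly labelled conforming mesh $\mathcal T_{\rm in}$ [S08]. Let $\mathcal K$ be the set of its simplices and all their descendants. Let $\mathbb T$ be the set of its conforming refinements. Put $h_K=|K|^{1/d}$, and $h_F=\operatorname{diam}F$ for faces $F$. We use two known facts [BDD, S08].

* **(M1)** The simplices of $\mathcal K$ fall into finitely many similarity classes.
* **(M2)** Let $\mathcal T_0=\mathcal T_{\rm in}$, and let $\mathcal T_{k+1}$ be the coarsest conforming refinement of $\mathcal T_k$ that bisects all elements of $\mathcal M_k\subset\mathcal T_k$. Then $\#\mathcal T_\ell-\#\mathcal T_{\rm in}\le C_{\rm cl}\sum_{k<\ell}\#\mathcal M_k$, with a fixed $C_{\rm cl}\ge1$.

For $K\in\mathcal T$, let $\omega(K)$ be the set of elements of $\mathcal T$ that meet $K$, and let $\omega^n(K)$ be the $n$-fold iterated patch.

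### Discrete problems

Let $P_{\mathcal T}$ be the space of piecewise polynomials of degree at most $p$. Take either $V_{\mathcal T}=P_{\mathcal T}$ for all $\mathcal T$, or $V_{\mathcal T}=P_{\mathcal T}\cap H_0^1(\Omega)$ for all $\mathcal T$.

Give each face a unit normal $n_F$ pointing from $K^-$ to $K^+$. Put $[v]=v^--v^+$ and $\{v\}=(v^-+v^+)/2$. On boundary faces, $n_F$ points outward and $[v]=\{v\}=v$. For $0\le i<m$ let
$$N_iv=(-1)^{m-1-i}\,\partial_{n_F}D^i\Delta^{m-1-i}v,$$
and define
$$j_F(v)^2=\sum_{i<m}h_F^{2(i-m)+1}\|[D^iv]\|_F^2,\qquad \mu_F(v)^2=\sum_{i<m}h_F^{2(m-i)-1}\|[N_iv]\|_F^2,$$
with $\mu_F=0$ on boundary faces. The local norm and the residual indicator are
$$\|v\|_{\mathcal T,K}^2=\|D^mv\|_K^2+\sum_{F\subset\partial K}j_F(v)^2,$$
$$\eta_{\mathcal T}(v,K)^2=h_K^{2m}\|f-Lv\|_K^2+\sum_{F\subset\partial K}\big(j_F(v)^2+\mu_F(v)^2\big).$$
**Convention.** Replacing $K$ by a set of elements means taking the root of the sum of squares over that set. We abbreviate $\|v\|_{\mathcal T}=\|v\|_{\mathcal T,\mathcal T}$.

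The discrete solution $u_{\mathcal T}\in V_{\mathcal T}$ satisfies $a_{\mathcal T}(u_{\mathcal T},v)=(f,v)$ for all $v\in V_{\mathcal T}$, where
$$a_{\mathcal T}(w,v)=(D^mw,D^mv)-\sum_F\sum_{i<m}\int_F\{N_iw\}:[D^iv]+\sum_{K\in\mathcal T}s_{\mathcal T,K}(w,v).$$
We make two assumptions, uniformly in $\mathcal T\in\mathbb T$.

* **(H1) Locality.** The bilinear form $s_{\mathcal T,K}$ depends only on $\omega(K)$ and on the restrictions of its arguments to $\omega(K)$. It satisfies
$$|s_{\mathcal T,K}(w,v)|\le C_s\sum_{F\subset\partial K}\big(j_F(w)+\mu_F(w)\big)\,\|v\|_{\mathcal T,\omega(K)}.$$
* **(H2) Coercivity.** There is $\alpha>0$ with $a_{\mathcal T}(v,v)\ge\alpha\|v\|_{\mathcal T}^2$ on $V_{\mathcal T}$.

**Examples.** Lagrange elements correspond to $m=1$, continuous $V_{\mathcal T}$ and $s_{\mathcal T,K}=0$. Interior penalty methods have
$$\sum_Ks_{\mathcal T,K}(w,v)=\sum_F\sum_{i<m}\int_F[D^iw]:\big(\sigma_ih_F^{2(i-m)+1}[D^iv]-\kappa\{N_iv\}\big),$$
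with each face term shared equally by the adjacent elements. The values $\kappa=1,0,-1$ give SIPG, IIPG and NIPG. Taking $m=2$ and continuous $V_{\mathcal T}$ gives the $C^0$ interior penalty method. LDG adds products of local liftings of $[w]$ and $[v]$, and face terms pairing $[w]$ with $[N_0v]$ and $[N_0w]$ with $[v]$.

In each case (H1) follows from inverse estimates. For NIPG, (H2) holds for all $\sigma_i>0$.

### Errors and the algorithm

Fix a degree $p'\ge\max\{0,p-2m\}$ and set
$$\operatorname{osc}(K)=h_K^m\min_{\deg\pi\le p'}\|f-\pi\|_K,\qquad e(K)^2=\min_{\deg\pi\le p}\|D^m(u-\pi)\|_K^2+\operatorname{osc}(K)^2,$$
$$\operatorname{err}_{\mathcal T}^2=\|u-u_{\mathcal T}\|_{\mathcal T}^2+\operatorname{osc}(\mathcal T)^2.$$
Restricting the minimizing polynomials shows that
$$e(\mathcal U)\le e(K)\quad\text{if $\mathcal U$ consists of non-overlapping descendants of $K$.}\tag{2.1}$$

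Write $\eta_{\mathcal T}(\mathcal U)=\eta_{\mathcal T}(u_{\mathcal T},\mathcal U)$ and $\eta_{\mathcal T}=\eta_{\mathcal T}(\mathcal T)$. An index $k$ stands for $\mathcal T_k$.

**Algorithm.** Fix $\theta\in(0,1)$ and $C_{\rm mark}\ge1$, and start from $\mathcal T_0=\mathcal T_{\rm in}$. On $\mathcal T_\ell$, compute $u_\ell$. Choose $\mathcal M_\ell\subset\mathcal T_\ell$ with
$$\eta_\ell(\mathcal M_\ell)^2\ge\theta\,\eta_\ell^2$$
and with cardinality at most $C_{\rm mark}$ times the smallest possible. Refine as in (M2).

All constants below, including those in $\lesssim$ and $\simeq$, depend only on $\Omega,\mathcal T_{\rm in},m,p,p',C_s,\alpha$. Those in Theorem A and its proof may also depend on $\theta$ and $C_{\rm mark}$. None depends on $f$.

**Theorem A.** Under (H1) and (H2) there are $C<\infty$ and $q<1$ such that the algorithm satisfies the following.

1. *Linear convergence:* $\operatorname{err}_{\ell+n}\le Cq^n\operatorname{err}_\ell$ for all $\ell,n\ge0$.
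2. *Instance optimality:* for every $\ell$ and every finite partition $\mathcal P\subset\mathcal K$ of $\Omega$, conforming or not,
$$\#\mathcal T_\ell\ge C\,\#\mathcal P\quad\Longrightarrow\quad\operatorname{err}_\ell\le e(\mathcal P).$$

For $\mathcal P\in\mathbb T$ we have $e(\mathcal P)\le\operatorname{err}_{\mathcal P}$. So the algorithm matches the total error of every mesh that is smaller by a fixed factor. In particular, it is rate optimal.

**Theorem B (quasi-orthogonality).** Under (H1) and (H2) there is $\delta>0$ with the following property. Let $\mathcal T_0,\mathcal T_1,\dots$ be any sequence of successive refinements in $\mathbb T$, with arbitrary first mesh. Then, for all $N\ge1$,
$$\sum_{k<N}\Big(\eta_k(\mathcal T_k\setminus\mathcal T_{k+1})^2+\|D^m(u_{k+1}-u_k)\|_\Omega^2\Big)\lesssim N^{1-\delta}\eta_0^2.$$

## 3. Local estimates

The estimates in this section are of a standard kind [KP03, Gu, V]. We derive them in the generality needed.

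The symbol $\widetilde K$ denotes $\omega^n(K)$, where $n$ is an absolute number that may differ between estimates. These patches have bounded overlap and boundedly many elements, all of size $\simeq h_K$. Vertex patches are connected through faces, since $\Omega$ is Lipschitz. By (M1) they fall into finitely many similarity classes.

Put $\|v\|_{*,K}^2=h_K^{-2m}\|v\|_K^2+\|D^mv\|_K^2$. Let $\eta^0_{\mathcal T}$ be the indicator with $f=0$, so that
$$\eta_{\mathcal T}(w+v,K)\le\eta_{\mathcal T}(w,K)+\eta^0_{\mathcal T}(v,K).$$
The trace inequality reads $h_K^{i-m+1/2}\|D^iv\|_{\partial K}\lesssim\|v\|_{*,K}$ for $i<m$. Together with inverse estimates it gives
$$\|v\|_{\mathcal T,K}\lesssim\|v\|_{*,\widetilde K}\ \ (v\text{ piecewise }H^m),\qquad \eta_{\mathcal T}^0(v,K)\lesssim\|v\|_{\mathcal T,\widetilde K}\ \ (v\in P_{\mathcal T}).\tag{3.1}$$
Likewise, $a_{\mathcal T}$ is uniformly bounded on $V_{\mathcal T}$.

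Let $\Pi=\Pi_{\mathcal T}$ be the $L^2$ projection onto $P_{\mathcal T}$. If $V_{\mathcal T}=P_{\mathcal T}$, put $I_{\mathcal T}=\Pi$. Otherwise let $I_{\mathcal T}$ be $\Pi$ followed by averaging at the Lagrange nodes, with value zero on $\partial\Omega$. Then $I_{\mathcal T}$ is a projection onto $V_{\mathcal T}$, and $(I_{\mathcal T}v)|_K$ depends only on $\omega(K)$ and on $v$ there.

Averaging changes a piecewise polynomial $v$ in $L^2(K)$ by $\lesssim\sum_{F\cap K\ne\emptyset}h_F^{1/2}\|[v]\|_F$. This fact and the Bramble–Hilbert lemma give
$$\begin{aligned}
\|I_{\mathcal T}v\|_{*,K}&\lesssim h_K^{-m}\|v\|_{\widetilde K}&&(v\in L^2(\Omega)),\\
\|v-\Pi v\|_{*,K}&\lesssim\min_{\deg\pi\le p}\|D^m(v-\pi)\|_K&&(v\in H^m(K)),\\
\|\phi-I_{\mathcal T}\phi\|_{*,K}&\lesssim\|\phi-\Pi\phi\|_{*,\widetilde K}&&(\phi\in H).
\end{aligned}\tag{3.2}$$

**Lemma 1.** Let $v\in P_{\mathcal T}$.

(a) There is $J_{\mathcal T}v\in H$, smooth on each element, such that
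$$h_K^{i-m+d/2}\|D^i(v-J_{\mathcal T}v)\|_{L^\infty(K)}\lesssim\sum_{F\cap K\ne\emptyset}j_F(v)\qquad(0\le i\le m+1).$$

(b) We have $\eta_{\mathcal T}(v,K)\lesssim\|u-v\|_{\mathcal T,\widetilde K}+\operatorname{osc}(\widetilde K)$.

*Proof.* (a) Let $z$ be a vertex with patch $\omega_z$ of diameter $h_z$. Let $v_z$ be the $L^2(\omega_z)$ projection of $v$ onto the piecewise polynomials of degree $\le p$ with $j_F=0$ for all faces $F\ni z$. Norm equivalence on the quotient space and scaling give
$$h_z^{-m}\|v-v_z\|_{\omega_z}\lesssim\sum_{F\ni z}j_F(v).$$

Let $\varphi_z$ be the hat function. The sets $\{\varphi_z\ge1/(d+1)\}$ cover $\overline\Omega$. So there is a smooth partition of unity $(\chi_z)$ on $\overline\Omega$ with $|D^i\chi_z|\lesssim h_z^{-i}$ and with $\chi_z=0$ where $\varphi_z\le1/(2d+2)$.

Each $\chi_zv_z$ has $j_F=0$ on all faces, including boundary faces, and hence lies in $H$. Put $J_{\mathcal T}v=\sum_z\chi_zv_z$. Now apply the product rule and inverse estimates to $v-J_{\mathcal T}v=\sum_z\chi_z(v-v_z)$.

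(b) Let $D$ be the interior of the union of two elements sharing a face $F$. On pairs $(g,v)$ of piecewise polynomials of degrees $p'$ and $p$, consider the seminorm
$$j_F(v)+\sup_{0\ne\phi\in C_c^\infty(D)}\frac{(g,\phi)-(D^mv,D^m\phi)}{\|D^m\phi\|_D}.$$
If it vanishes, then $v\in H^m(D)$ and $Lv=g$ in $D$. Interior regularity gives $v\in H^{2m}_{\rm loc}(D)$, so $\mu_F(v)=0$. By finite dimensionality and scaling, the seminorm dominates $\mu_F(v)$. On a single element, the supremum dominates $h_K^m\|g-Lv\|_K$ in the same way.

Take for $g$ the elementwise $L^2$ projection of $f$. The supremum is then $\lesssim\|D^m(u-v)\|_D+h_K^m\|f-g\|_D$. Finally, $j_F(v)=j_F(u-v)$. ∎

For $w,v\in V_{\mathcal T}$ and $\phi\in H$ define
$$d_{\mathcal T,K}(w,v,\phi)=(f-Lw,v-\phi)_K-\frac12\sum_{\substack{F\subset\partial K\\F\not\subset\partial\Omega}}\sum_{i<m}\int_F[N_iw]:D^i(v-\phi)|_K-s_{\mathcal T,K}(w,v).$$
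Integrating by parts $m$ times on each element gives
$$(f,v)-a_{\mathcal T}(w,v)=(D^m(u-w),D^m\phi)+\sum_{K\in\mathcal T}d_{\mathcal T,K}(w,v,\phi).\tag{3.3}$$
The trace inequality and (H1) give
$$|d_{\mathcal T,K}(w,v,\phi)|\lesssim\eta_{\mathcal T}(w,K)\big(\|v-\phi\|_{*,\widetilde K}+\|D^m\phi\|_{\widetilde K}\big).\tag{3.4}$$
By (3.1), (3.2) and Lemma 1(b),
$$\|u-I_{\mathcal T}u\|_{\mathcal T,K}+\eta_{\mathcal T}(I_{\mathcal T}u,K)\lesssim e(\widetilde K).\tag{3.5}$$

**Lemma 2.** We have $\eta_{\mathcal T}\simeq\operatorname{err}_{\mathcal T}\simeq e(\mathcal T)$.

*Proof.* Clearly $e(\mathcal T)\le\operatorname{err}_{\mathcal T}$. Use (3.3) with $w=I_{\mathcal T}u$, $v=u_{\mathcal T}-w$ and $\phi=J_{\mathcal T}v$. Then (3.4), (3.5) and Lemma 1(a) give $\alpha\|v\|_{\mathcal T}^2\lesssim e(\mathcal T)\|v\|_{\mathcal T}$. Hence $\operatorname{err}_{\mathcal T}\lesssim e(\mathcal T)$.

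Lemma 1(b) gives $\eta_{\mathcal T}\lesssim\operatorname{err}_{\mathcal T}$. For the converse, use (3.3) with $w=u_{\mathcal T}$, $\phi=u-J_{\mathcal T}u_{\mathcal T}$ and $v=I_{\mathcal T}\phi$. The left side vanishes, so
$$|(D^m(u-u_{\mathcal T}),D^m\phi)|\lesssim\eta_{\mathcal T}\|D^m\phi\|_\Omega.$$
Since $\|D^m(u_{\mathcal T}-J_{\mathcal T}u_{\mathcal T})\|_\Omega\lesssim\eta_{\mathcal T}$, we obtain $\|D^m\phi\|_\Omega\lesssim\eta_{\mathcal T}$ and then $\|u-u_{\mathcal T}\|_{\mathcal T}\lesssim\eta_{\mathcal T}$. Also $\operatorname{osc}(\mathcal T)\le\eta_{\mathcal T}$, because $Lu_{\mathcal T}$ has degree at most $p'$. ∎

## 4. One coordinate space for all meshes

The construction combines multilevel frames [O] with the auxiliary space idea [X].

Let $\psi\in C^{m+1}(\mathbb R^d)$ be the tensor product cardinal B-spline of order $m+3$. For $\lambda=(j,k)\in\mathbb N_0\times\mathbb Z^d$ put
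$$h_\lambda=2^{-j},\qquad\psi_\lambda=h_\lambda^{m-d/2}\psi(2^j\cdot-k),\qquad Q_\lambda=\operatorname{supp}\psi_\lambda.$$
Let $\Lambda=\{\lambda:Q_\lambda\subset\Omega\}$ and $\Psi x=\sum_{\lambda\in\Lambda}x_\lambda\psi_\lambda$. Define conjugate exponents $r<2<r'$ by
$$\frac1r=\frac12+\frac1{2d}.$$

**Lemma 3.** Let $W$ be a matrix with columns indexed by $\Lambda$ and rows indexed by $\Lambda$ or $\mathcal K$. Suppose that $W_{i\lambda}=0$ unless $h_i\lesssim h_\lambda$ and the cube or simplex of index $i$ meets $Q_\lambda$. Suppose also that $|W_{i\lambda}|\lesssim(h_i/h_\lambda)^{s+d/2}$.

If $s=1$, then $W$ is bounded on $\ell^r$, $\ell^2$ and $\ell^{r'}$. If $s=0$, then $W$ is bounded on $\ell^{r'}$.

*Proof.* The part of $W$ with $h_i/h_\lambda\simeq2^{-n}$ has $O(1)$ entries per row and $O(2^{nd})$ entries per column. Its norm on $\ell^t$ is therefore $\lesssim2^{-n(s+d/2-d/t)}$. In each listed case this is summable in $n$. ∎

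Let $G_{\mu\lambda}=(D^m\psi_\lambda,D^m\psi_\mu)$. Since $D^m\psi_\mu$ has mean zero, we may subtract a constant from $D^m\psi_\lambda$. This gives $|G_{\mu\lambda}|\lesssim(h_\mu/h_\lambda)^{1+d/2}$ for $h_\mu\le h_\lambda$. By Lemma 3, symmetry and duality,
$$G\text{ is bounded on }\ell^2\text{ and on }\ell^r.\tag{4.1}$$
In particular, $\Psi:\ell^2(\Lambda)\to H$ is bounded.

**Lemma 4.** Every $\phi\in H$ equals $\Psi x$ for some $x$ with $\|x\|_{\ell^2}\lesssim\|D^m\phi\|_\Omega$.

*Proof.* Extend $\phi$ by zero. Let $Z_j$ be the standard local projection onto splines of level $j$ on $\mathbb R^d$, with $L^2$-bounded coefficient functionals supported in the cubes $Q_\lambda$. It satisfies
$$\|v-Z_jv\|_{\mathbb R^d}\lesssim\|v\|_{\mathbb R^d},\qquad \|v-Z_jv\|_{\mathbb R^d}\lesssim2^{-j(m+1)}\|D^{m+1}v\|_{\mathbb R^d}.$$
Splitting $\widehat\phi$ at $|\xi|=2^j$ gives
$$\sum_j4^{jm}\|\phi-Z_j\phi\|_{\mathbb R^d}^2\lesssim\int\sum_j4^{jm}\min\{1,2^{-j}|\xi|\}^{2m+2}|\widehat\phi|^2\,d\xi\lesssim\|D^m\phi\|_\Omega^2.$$

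Obtain $\phi_j$ from $Z_j\phi$ by deleting the terms with $\lambda\notin\Lambda$. The deleted part is bounded in $L^2$ by the norm of $\phi$ on a boundary strip of width $O(2^{-j})$. Hardy's inequality $\|\operatorname{dist}(\cdot,\partial\Omega)^{-m}\phi\|_\Omega\lesssim\|D^m\phi\|_\Omega$ therefore gives
$$\sum_j4^{jm}\|\phi-\phi_j\|_\Omega^2\lesssim\|D^m\phi\|_\Omega^2.$$

Put $\phi_{-1}=0$. By the refinement equation, $\phi_j-\phi_{j-1}$ is a combination of the $\psi_\lambda$ of level $j$ with $\lambda\in\Lambda$. By $L^2$-stability of B-splines, its coefficients have norm $\simeq2^{jm}\|\phi_j-\phi_{j-1}\|_\Omega$. Summing over $j$ proves the claim. ∎

### Resolved indices

There is $c_0>0$ such that elements $K,K'\in\mathcal T$ meet whenever $\operatorname{dist}(K,K')\le c_0h_K$. Indeed, the sum of the hat functions of the vertices of $K$ has Lipschitz constant $\lesssim h_K^{-1}$ on $\overline\Omega$. It equals one on $K$ and vanishes on elements disjoint from $K$.

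Let $\Lambda_{\mathcal T}$ be the finite set of $\lambda\in\Lambda$ such that $\operatorname{diam}Q_\lambda>c_0h_K$ for all $K\in\mathcal T$ meeting $Q_\lambda$. This set grows under refinement. If $Q_\lambda$ meets $K\in\mathcal T$, the choice of $c_0$ has two consequences:

* whether $\lambda\in\Lambda_{\mathcal T}$ is determined by $\omega(K)$;
* $h_K\lesssim h_\lambda$ if $\lambda\in\Lambda_{\mathcal T}$, and $h_\lambda\lesssim h_K$ otherwise.

Let $X$ be the Hilbert space of square summable families $x=(x_i)_{i\in\Lambda\sqcup\mathcal K}$. Here $x_\lambda\in\mathbb R$, while $x_K$ is a polynomial of degree $\le p$ on $K$, extended by zero, with norm $|x_K|=h_K^{-m}\|x_K\|_K$. Write $\|x\|_t$ for the $\ell^t$ norm of $(|x_i|)$, and $\|x\|=\|x\|_2$. Define
$$\Psi_{\mathcal T}x=\sum_{\lambda\in\Lambda_{\mathcal T}}x_\lambda\psi_\lambda,\qquad S_{\mathcal T}x=I_{\mathcal T}\Big(\Psi_{\mathcal T}x+\sum_{K\in\mathcal T}x_K\Big)\in V_{\mathcal T}.$$

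For $K\in\mathcal K$ and $s\in\{0,1\}$ put
$$\beta_K^s(x)=|x_K|+\sum_{\substack{\lambda\in\Lambda,\ Q_\lambda\cap K\ne\emptyset\\ \operatorname{diam}Q_\lambda>c_0h_K}}(h_K/h_\lambda)^{s+d/2}|x_\lambda|.$$
These seminorms do not depend on a mesh. By Lemma 3,
$$\|\beta^1(x)\|_{\ell^t(\mathcal K)}\lesssim\|x\|_t\quad(t=r,2,r'),\qquad\|\beta^0(x)\|_{\ell^{r'}(\mathcal K)}\lesssim\|x\|_{r'}.\tag{4.2}$$

**Lemma 5.** For $x\in X$ and $K\in\mathcal T$,
$$\|S_{\mathcal T}x-\Psi_{\mathcal T}x\|_{*,K}+\eta_{\mathcal T}^0(S_{\mathcal T}x,K)\lesssim\beta^1_{\widetilde K}(x),\qquad\|D^m\Psi_{\mathcal T}x\|_K\lesssim\beta_K^0(x),\tag{4.3}$$
$$\|S_{\mathcal T}x-\Psi x\|_{*,\mathcal T}+\|S_{\mathcal T}x\|_{\mathcal T}\lesssim\|x\|.\tag{4.4}$$
Moreover, every $v\in V_{\mathcal T}$ equals $S_{\mathcal T}x$ for some $x$ with $\|x\|\lesssim\|v\|_{\mathcal T}$.

*Proof.* Put $\phi=\Psi_{\mathcal T}x$ and $v=S_{\mathcal T}x$. Termwise differentiation gives
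$$\|D^m\phi\|_K\lesssim\beta_K^0(x),\qquad h_K\|D^{m+1}\phi\|_K\lesssim\beta_K^1(x).$$
Now (3.2) bounds $\|v-\phi\|_{*,K}$, and hence also $j_F(v)=j_F(v-\phi)$.

The other terms of $\eta_{\mathcal T}^0(v,K)$ do not change if we subtract from $v$ a polynomial $\pi$ of degree $\le m$. They are therefore bounded by the norm of $D^m(v-\pi)$ on the union of $K$ and its face neighbours. Choose $D^m\pi$ to be the mean of $D^m\phi$ on that union. Poincaré's inequality completes the proof of (4.3).

Next we show
$$\|(\Psi-\Psi_{\mathcal T})x\|_{*,\mathcal T}\lesssim\|x\|.\tag{4.5}$$
The derivative term is bounded by (4.1). Put $\Phi_j=\sum_{h_\lambda=2^{-j}}2^{jm}|x_\lambda\psi_\lambda|$, so that $\sum_j\|\Phi_j\|_\Omega^2\lesssim\|x\|^2$. On $K\in\mathcal T$ we have pointwise
$$h_K^{-m}|(\Psi-\Psi_{\mathcal T})x|\le\sum_{2^{-j}\lesssim h_K}(2^{-j}/h_K)^m\Phi_j\lesssim\Big(\sum_j\Phi_j^2\Big)^{1/2}.$$
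This proves (4.5). Estimate (4.4) follows from (3.1) and (4.1)–(4.3).

Finally, let $v\in V_{\mathcal T}$ be arbitrary. Choose $(x_\lambda)$ by Lemma 4 with $\Psi x=J_{\mathcal T}v$. Set $x_K=\Pi(v-\Psi_{\mathcal T}x)|_K$ for $K\in\mathcal T$, and $x_K=0$ otherwise. Since $I_{\mathcal T}\Pi=I_{\mathcal T}$, we get $S_{\mathcal T}x=v$. Lemma 1(a) and (4.5) give $\|x\|\lesssim\|v\|_{\mathcal T}$. ∎

Define $A_{\mathcal T}:X\to X$ and, for $w\in V_{\mathcal T}$, the residual $\operatorname{res}_{\mathcal T}(w)\in X$ by
$$\langle A_{\mathcal T}x,y\rangle=a_{\mathcal T}(S_{\mathcal T}x,S_{\mathcal T}y),\qquad\langle\operatorname{res}_{\mathcal T}(w),y\rangle=(f,S_{\mathcal T}y)-a_{\mathcal T}(w,S_{\mathcal T}y).$$
Both take values in $X_{\mathcal T}=(\ker S_{\mathcal T})^\perp$. By Lemma 5, $\|S_{\mathcal T}x\|_{\mathcal T}\simeq\|x\|$ on this subspace. So (H2) gives
$$\|\operatorname{res}_{\mathcal T}(w)\|\simeq\|u_{\mathcal T}-w\|_{\mathcal T},\qquad\operatorname{res}_{\mathcal T}(w+S_{\mathcal T}x)=\operatorname{res}_{\mathcal T}(w)-A_{\mathcal T}x.\tag{4.6}$$
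The operator $A_{\mathcal T}$ is uniformly bounded on $X$ and uniformly coercive on $X_{\mathcal T}$. Expanding the square shows that there are $\tau>0$ and $q_0\in(0,1)$, independent of $\mathcal T$, with
$$\|(1-\tau A_{\mathcal T})x\|\le q_0\|x\|\qquad(x\in X_{\mathcal T}).\tag{4.7}$$

## 5. Quasi-orthogonality

The next lemma replaces the bound on triangular factors in [F17]. It runs the Neumann series on all levels at once. The levels are split into a bounded number of subgroups at each step.

**Lemma 6.** Let $R_k(x)=b_k-A_kx$, $k\ge0$, be affine maps on a Hilbert space $X$, with $\|A_k\|\le B$. Let $g:X\to\ell^2(\mathbb N_0)$ have Lipschitz constant at most $B$. Suppose that, for some $\tau>0$ and $q_0\in(0,1)$, and for all $x$ and $j\le k$,
$$\|R_k(x+\tau R_k(x))\|\le q_0\|R_k(x)\|,\qquad\|R_k(x)-R_j(x)\|^2\le\sum_{i=j}^{k-1}g_i(x)^2.$$
Put $E=\|R_0(0)\|+\|g(0)\|$ and $\rho=(1+q_0)/2$.

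There is an integer $M=M(B,\tau,q_0)\ge2$ such that, for each $n\ge0$, the set $\mathbb N_0$ splits into at most $M^n$ intervals $\mathcal I$, each with a point $x_{\mathcal I}$ satisfying
$$\sup_{k\in\mathcal I}\|R_k(x_{\mathcal I})\|\le\rho^nE,\qquad\Gamma_{\mathcal I}(x_{\mathcal I})\le\rho^nE.$$
Here $\Gamma_{\mathcal I}(x)^2=\sum_{k:\,k,k+1\in\mathcal I}g_k(x)^2$.

*Proof.* If $\Gamma_{\mathcal I}(x)\le a$ and $b>0$, we can cut $\mathcal I$ into at most $1+a^2/b^2$ intervals $\mathcal J$ with $\Gamma_{\mathcal J}(x)\le b$. To do so, scan from the left. Cut between $k$ and $k+1$, and restart the sum, whenever adding $g_k(x)^2$ would take the running sum above $b^2$. Each cut uses up more than $b^2$ of the total.

For $n=0$, or if $E=0$, take $\mathcal I=\mathbb N_0$ and $x_{\mathcal I}=0$.

Suppose that $\mathcal I$ and $x=x_{\mathcal I}$ satisfy both bounds with $a=\rho^nE>0$. Put $\varepsilon=(1-q_0)/(2\tau B)$. Cut $\mathcal I$ into at most $1+\varepsilon^{-2}$ intervals $\mathcal J$ with $\Gamma_{\mathcal J}(x)\le\varepsilon a$. In each of them choose $j\in\mathcal J$ and set $x'=x+\tau R_j(x)$. For every $k\in\mathcal J$,
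$$\|R_k(x')\|\le\|R_k(x+\tau R_k(x))\|+\tau B\|R_j(x)-R_k(x)\|\le(q_0+\tau B\varepsilon)a=\rho a.$$
Also $\Gamma_{\mathcal J}(x')\le(1+\tau B)a$. Cut $\mathcal J$ again, into at most $1+(1+\tau B)^2/\rho^2$ intervals on which $\Gamma(x')\le\rho a$. Assign the point $x'$ to all of them. This completes the induction. ∎

To obtain a bound in terms of $\eta_0$, we need a good starting point.

**Lemma 7.** Let $\mathcal T_0\in\mathbb T$ and $w=J_{\mathcal T_0}u_0$. There are numbers $c_K\ge0$ with $\sum_{K\in\mathcal K}c_K^2\lesssim\eta_0^2$ such that, for every refinement $\mathcal T\in\mathbb T$ of $\mathcal T_0$ and every $K\in\mathcal T$,
$$\eta_{\mathcal T}(I_{\mathcal T}w,K)+\|w-I_{\mathcal T}w\|_{*,K}\lesssim c_{\widetilde K}.$$

*Proof.* For $K\subset K_0\in\mathcal T_0$ put $\zeta=h_K/h_{K_0}$ and $\nu=\eta_0(\omega(K_0))$, with the patch taken in $\mathcal T_0$. Let $\chi_K=1$ if $K$ meets $\partial K_0$, and $\chi_K=0$ otherwise. Define
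$$c_K=h_K^m\|f-Lu_0\|_K+\zeta^{d/2}(\zeta+\chi_K)\,\nu.$$
Set $c_K=0$ for all other $K\in\mathcal K$.

The $n$-th generation below $K_0$ has $\zeta=2^{-n/d}$. It has $\zeta^{-d}$ members, of which $\lesssim\zeta^{1-d}$ meet $\partial K_0$. Its contribution to $\sum c_K^2$ is thus $\lesssim\zeta\nu^2$. Summing over $n$ and $K_0$ gives $\sum c_K^2\lesssim\eta_0^2$.

Put $z=w-u_0$, so that $\Pi w=u_0+\Pi z$ for $\Pi=\Pi_{\mathcal T}$. Lemma 1(a) gives
$$\|D^mz\|_K\lesssim\zeta^{d/2}\nu,\qquad h_K^{1+d/2}\|D^{m+1}z\|_{L^\infty(K_0)}\lesssim\zeta^{1+d/2}\nu.\tag{5.1}$$
Hence $\|w-\Pi w\|_{*,K}=\|z-\Pi z\|_{*,K}\lesssim c_K$. This also bounds the jumps $j_F(\Pi w)=j_F(\Pi w-w)$. We estimate the other parts of $\eta_{\mathcal T}(\Pi w,K)$ in turn.

* *The element residual.* Subtracting from $z$ its Taylor polynomial of degree $m$ at a point of $K$ does not change $L\Pi z$. Inverse estimates and (5.1) then give $h_K^m\|L\Pi z\|_K\lesssim\zeta^{1+d/2}\nu$. So $h_K^m\|f-L\Pi w\|_K\lesssim c_K$.
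* *Faces $F\not\subset\partial K_0$.* Here $\mu_F(u_0)=0$. The same subtraction gives $\mu_F(\Pi z)\lesssim\zeta^{1+d/2}\nu$.
* *Faces $F$ contained in a face $F_0$ of $K_0$.* Here $\chi=1$ for the elements adjacent to $F$. So (5.1) gives $\mu_F(\Pi z)\lesssim c_{\widetilde K}$. An $L^\infty$ inverse estimate on $F_0$ gives $\mu_F(u_0)\lesssim\zeta^{d/2}\mu_{F_0}(u_0)\le c_K$.

This proves the assertion with $\Pi$ in place of $I_{\mathcal T}$. The difference $I_{\mathcal T}w-\Pi w$ is controlled by (3.2) and (3.1). ∎

### Proof of Theorem B

Take $w$ and $c_K$ from Lemma 7. For $x\in X$ set
$$U_k(x)=I_kw+S_kx,\qquad W_k(x)=w+\Psi_kx,\qquad R_k(x)=\operatorname{res}_k(U_k(x)).$$
By (4.6) and (4.7), the maps $R_k$ satisfy the contraction hypothesis of Lemma 6.

Put $\gamma_\lambda(x)=|x_\lambda|$ and $\gamma_K(x)=c_K+\beta_K^1(x)$. By (4.2), the map $\gamma:X\to\ell^2(\Lambda\sqcup\mathcal K)$ has Lipschitz constant $\lesssim1$. Also $\|\gamma(0)\|\lesssim\eta_0$. Lemma 7 and (4.3) give a fixed $n_0$ such that
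$$\eta_k(U_k(x),K)+\|U_k(x)-W_k(x)\|_{*,K}\lesssim\|\gamma(x)\|_{\ell^2(\omega_k^{n_0}(K))}\qquad(K\in\mathcal T_k).\tag{5.2}$$

**Step 1: each index is affected boundedly often.** Define the *state* of an index at time $k$ as follows. For $\lambda\in\Lambda$, it records whether $\lambda\in\Lambda_k$. For $K\in\mathcal K$, it is the set $\omega_k^{n_0+3}(K)$, taken to be empty if $K\notin\mathcal T_k$.

Let $\Delta_{jk}$ be the set of indices whose states at times $j$ and $k$ differ. Then
$$\Delta_{jk}\subset\bigcup_{i=j}^{k-1}\Delta_{i,i+1}.\tag{5.3}$$
The state of $\lambda$ changes at most once. The state of $K$ is determined by which simplices of size $\simeq h_K$ and at distance $\lesssim h_K$ from $K$ belong to $\mathcal T_k$. There are boundedly many such simplices, and each enters and leaves the mesh at most once. Hence the sets $\Delta_{i,i+1}$ have bounded overlap.

**Step 2: comparison of two levels.** Fix $x$ and $j<k$, and omit the argument $x$. We claim that
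$$\eta_j(U_j,\mathcal T_j\setminus\mathcal T_k)+\|D^m(U_k-U_j)\|_\Omega+\|R_k-R_j\|\lesssim\Theta:=\|\gamma(x)\|_{\ell^2(\Delta_{jk})}.\tag{5.4}$$

Let $\mathcal C$ be the set of $K\in\mathcal T_j\cap\mathcal T_k$ with $\omega_j^3(K)=\omega_k^3(K)$. If $K\in\mathcal T_j\setminus\mathcal C$, then $\omega_j^3(K)\not\subset\mathcal T_k$. It follows that $\omega_j^{n_0}(K)\subset\Delta_{jk}$. The same holds with $j$ and $k$ exchanged. So (5.2) gives
$$\eta_i(U_i,\mathcal T_i\setminus\mathcal C)+\|U_i-W_i\|_{*,\mathcal T_i\setminus\mathcal C}\lesssim\Theta\qquad(i=j,k).\tag{5.5}$$
This bounds the first term of (5.4).

On an element $K$, the function $\Psi_iy$ depends on the mesh only through $\omega_i(K)$. The functions $S_iy$ and $U_i$ depend on it only through $\omega_i^2(K)$. Thus $U_j-W_j=U_k-W_k$ on $\mathcal C$. Moreover,
$$W_k-W_j=\sum_{\lambda\in\Lambda_k\setminus\Lambda_j}x_\lambda\psi_\lambda.$$
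So (4.1) and (5.5) bound the second term of (5.4).

For the third term, use (3.3) on both meshes with the same function $\phi=\Psi y$:
$$\langle R_j-R_k,y\rangle=(D^m(U_k-U_j),D^m\Psi y)+\sum_{K\in\mathcal T_j}d_{j,K}(U_j,S_jy,\Psi y)-\sum_{K\in\mathcal T_k}d_{k,K}(U_k,S_ky,\Psi y).$$
The terms with $K\in\mathcal C$ cancel, by (H1) and the locality just noted. By (3.4), (4.4) and (5.5), what remains is $\lesssim\Theta\|y\|$. This proves (5.4).

**Step 3: application of Lemma 6.** Put $g_k(x)=C\|\gamma(x)\|_{\ell^2(\Delta_{k,k+1})}$, where $C$ is the constant in (5.4). By (5.3) and (5.4), the second hypothesis of Lemma 6 holds. By bounded overlap, $g$ is uniformly Lipschitz and $\|g(0)\|\lesssim\eta_0$. Furthermore,
$$\|R_0(0)\|\simeq\|I_0(u_0-w)\|_{\mathcal T_0}\lesssim\eta_0$$
by (4.6), (3.2) and Lemma 1(a). So Lemma 6 applies with $E\lesssim\eta_0$.

Let $\xi_k=\eta_k(\mathcal T_k\setminus\mathcal T_{k+1})+\|D^m(u_{k+1}-u_k)\|_\Omega$. Suppose that $k$ and $k+1$ lie in one interval $\mathcal I$ of the $n$-th partition. Compare $u_k$ and $u_{k+1}$ with $U_k(x_{\mathcal I})$ and $U_{k+1}(x_{\mathcal I})$. Then (3.1), (4.6) and (5.4) give
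$$\xi_k\lesssim\|R_k(x_{\mathcal I})\|+\|R_{k+1}(x_{\mathcal I})\|+g_k(x_{\mathcal I})\lesssim\rho^n\eta_0.$$
Fewer than $M^n$ indices $k$ are not of this kind. Hence the $i$-th largest of the numbers $\xi_0,\dots,\xi_{N-1}$ is $\lesssim i^{-a}\eta_0$, where $a=\log(1/\rho)/\log M>0$. Summing the squares proves the theorem with $\delta=\min\{2a,1/2\}$. ∎

## 6. Concentration of the estimator

The next result extends estimator concentration [DS] to our class of methods. If the local best errors are concentrated on few elements, then so are the computed indicators.

**Proposition 8.** For each $\varepsilon>0$ there is $C_\varepsilon$ with the following property. For all $\mathcal T\in\mathbb T$ and $\mathcal R\subset\mathcal T$ there is $\mathcal S\subset\mathcal T$ with
$$\#\mathcal S\le C_\varepsilon\#\mathcal R,\qquad\eta_{\mathcal T}(\mathcal T\setminus\mathcal S)\le\varepsilon\,\eta_{\mathcal T}+C_\varepsilon\,e(\mathcal T\setminus\mathcal R).$$

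*Proof.* If $\mathcal R=\emptyset$, use Lemma 2. Assume now that $\mathcal R\ne\emptyset$, and write $S,A,I$ for $S_{\mathcal T},A_{\mathcal T},I_{\mathcal T}$. For $K\in\mathcal T$ put
$$Y_K(y)=\|Sy-\Psi_{\mathcal T}y\|_{*,\widetilde K}+\|D^m\Psi_{\mathcal T}y\|_{\widetilde K},$$
with the patch from (3.4). By (4.1)–(4.3),
$$\|Y(y)\|_{\ell^2(\mathcal T)}\lesssim\|y\|_2,\qquad\|Y(y)\|_{\ell^{r'}(\mathcal T)}\lesssim\|y\|_{r'}.\tag{6.1}$$

**Step 1: $A$ is uniformly bounded on $\ell^r$.** Use (3.3) and (3.4) for the data $f=0$, $u=0$, with $w=Sx$, $v=Sy$ and $\phi=\Psi_{\mathcal T}y$. With (4.3) this gives
$$|\langle Ax,y\rangle|\lesssim|(D^m\Psi_{\mathcal T}x,D^m\Psi_{\mathcal T}y)|+\sum_{K\in\mathcal T}\beta^1_{\widetilde K}(x)\,Y_K(y).$$
By (4.1), (4.2) and (6.1), the right side is $\lesssim\|x\|_r\|y\|_{r'}$.

**Step 2: splitting the residual.** Let $b=\operatorname{res}_{\mathcal T}(Iu)$. By (3.3), $b=\sum_{K\in\mathcal T}b^K$, where
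$$\langle b^K,y\rangle=(D^m(u-Iu),D^m\Psi_{\mathcal T}y)_K+d_{\mathcal T,K}(Iu,Sy,\Psi_{\mathcal T}y).$$
Put $\tilde e_K=e(\widetilde K)$, with the patch from (3.5). Then $|\langle b^K,y\rangle|\lesssim\tilde e_KY_K(y)$.

Let $\mathcal R'$ be the set of $K$ for which this patch contains an element of $\mathcal R$. Then $\#\mathcal R'\lesssim\#\mathcal R$. Put $b'=\sum_{K\in\mathcal R'}b^K$ and $b''=b-b'$. Duality, (6.1), Hölder's inequality and Lemma 2 give $\|b\|\lesssim\eta_{\mathcal T}$ and
$$\begin{aligned}
\|b'\|_r&\lesssim\|\tilde e\|_{\ell^r(\mathcal R')}\lesssim(\#\mathcal R)^{1/(2d)}\eta_{\mathcal T},\\
\|b''\|_2&\lesssim\|\tilde e\|_{\ell^2(\mathcal T\setminus\mathcal R')}\lesssim e(\mathcal T\setminus\mathcal R).
\end{aligned}\tag{6.2}$$

**Step 3: truncating the Neumann series.** Let $B_n=\tau\sum_{i<n}(1-\tau A)^i$. By Step 1, its norms on $\ell^r$ and $\ell^2$ are bounded in terms of $n$. By (4.6), the residual of $Iu+SB_nb$ is $(1-\tau A)^nb$. Since $b\in X_{\mathcal T}$, (4.7) gives
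$$u_{\mathcal T}=Iu+SB_nb'+SB_nb''+z,\qquad\|z\|_{\mathcal T}\lesssim q_0^n\eta_{\mathcal T}.$$
Hence $\eta_{\mathcal T}(K)\le\xi'_K+\xi''_K$, where
$$\begin{aligned}
\xi'_K&=1_{\mathcal R'}(K)\,\eta_{\mathcal T}(Iu,K)+\eta^0_{\mathcal T}(SB_nb',K),\\
\xi''_K&=1_{\mathcal T\setminus\mathcal R'}(K)\,\eta_{\mathcal T}(Iu,K)+\eta^0_{\mathcal T}(SB_nb''+z,K).
\end{aligned}$$
By (3.1), (3.5), (4.2), (4.3) and (6.2),
$$\|\xi'\|_{\ell^r}\le C(n)(\#\mathcal R)^{1/(2d)}\eta_{\mathcal T},\qquad\|\xi''\|_{\ell^2}\le Cq_0^n\eta_{\mathcal T}+C(n)\,e(\mathcal T\setminus\mathcal R),$$
where $C$ does not depend on $n$. Fix $n$ with $Cq_0^n\le\varepsilon/2$.

**Step 4: removing the largest entries.** Let $\mathcal S$ index the $N$ largest entries of $\xi'$, or let $\mathcal S=\mathcal T$ if $\#\mathcal T\le N$. Every remaining entry is at most $N^{-1/r}\|\xi'\|_{\ell^r}$. Therefore
$$\|\xi'\|_{\ell^2(\mathcal T\setminus\mathcal S)}\le N^{-1/(2d)}\|\xi'\|_{\ell^r}.$$
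For $N=\lceil(2C(n)/\varepsilon)^{2d}\rceil\,\#\mathcal R$, this is at most $\varepsilon\eta_{\mathcal T}/2$. ∎

## 7. Proof of Theorem A

**Linear convergence.** By (2.1), $e(\mathcal T_k)$ is nonincreasing. All marked elements are refined, so $\theta\eta_k^2\le\eta_k(\mathcal T_k\setminus\mathcal T_{k+1})^2$. Apply Lemma 2 and Theorem B, starting at $\mathcal T_\ell$:
$$N\,e(\mathcal T_{\ell+N})^2\le\sum_{k=\ell}^{\ell+N-1}e(\mathcal T_k)^2\lesssim\sum_{k=\ell}^{\ell+N-1}\eta_k(\mathcal T_k\setminus\mathcal T_{k+1})^2\lesssim N^{1-\delta}e(\mathcal T_\ell)^2.$$
For a fixed large $N$ we obtain $e(\mathcal T_{\ell+N})\le\frac12e(\mathcal T_\ell)$ for all $\ell$. Monotonicity and Lemma 2 give the first assertion with $q=2^{-1/N}$.

**Instance optimality.** The idea is to charge the elements marked at step $k$ to those bisections of $\mathcal P$ that the algorithm itself performs within the next few steps.

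Suppose that $\operatorname{err}_\ell>e(\mathcal P)$. We must show that $\#\mathcal T_\ell\lesssim\#\mathcal P$.

Let $\mathcal B\subset\mathcal K$ be the set of simplices that are bisected in the construction of $\mathcal P$. Then $\#\mathcal B=\#\mathcal P-\#\mathcal T_{\rm in}$. For an integer $n\ge1$ chosen below, and for $0\le k\le\ell-n$, put
$$\mathcal R_k=\mathcal B\cap(\mathcal T_k\setminus\mathcal T_{k+n}).$$
The algorithm bisects a given simplex at most once. If it does so in passing from $\mathcal T_j$ to $\mathcal T_{j+1}$, that simplex can lie in $\mathcal R_k$ only for $j-n<k\le j$. Thus
$$\sum_{0\le k\le\ell-n}\#\mathcal R_k\le n\,\#\mathcal B.\tag{7.1}$$

An element of $\mathcal T_k\setminus\mathcal R_k$ either belongs to $\mathcal T_{k+n}$ or is contained in an element of $\mathcal P$. By (2.1), linear convergence and Lemma 2,
$$e(\mathcal T_k\setminus\mathcal R_k)\le e(\mathcal T_{k+n})+e(\mathcal P)\le\operatorname{err}_{k+n}+\operatorname{err}_\ell\le C_1q^n\eta_k,$$
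where $C_1$ does not depend on $n$.

Take $\varepsilon=\frac12\sqrt{1-\theta}$, and fix $n$ with $C_\varepsilon C_1q^n\le\varepsilon$. Proposition 8 yields $\mathcal S_k\subset\mathcal T_k$ with
$$\#\mathcal S_k\le C_\varepsilon\#\mathcal R_k,\qquad\eta_k(\mathcal T_k\setminus\mathcal S_k)^2\le(1-\theta)\eta_k^2.$$
So $\mathcal S_k$ satisfies the Dörfler criterion, and $\#\mathcal M_k\le C_{\rm mark}C_\varepsilon\#\mathcal R_k$.

Put $\Sigma_k=\#\mathcal T_{\rm in}+\sum_{j<k}\#\mathcal M_j$. By (7.1),
$$\Sigma_{\max\{0,\ell-n\}}\le(1+nC_{\rm mark}C_\varepsilon)\,\#\mathcal P.$$
By (M2), $\#\mathcal M_k\le\#\mathcal T_k\le C_{\rm cl}\Sigma_k$, so $\Sigma_{k+1}\le(1+C_{\rm cl})\Sigma_k$. Consequently
$$\#\mathcal T_\ell\le C_{\rm cl}(1+C_{\rm cl})^n(1+nC_{\rm mark}C_\varepsilon)\,\#\mathcal P.$$
The number $n$ does not depend on $f$, $\ell$ or $\mathcal P$. Any $C$ larger than the constant on the right gives the second assertion. ∎
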